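\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,esint,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cp}{\mathbf C^s_{p,\gamma}}
\newcommand{\dd}{\mathsf d}
\newcommand{\hB}{\frac12B}

\title[Unique continuation for the fractional $p$-Laplacian]{Unique continuation from points and measurable sets for the fractional $p$-Laplacian with $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fractional $p$-Laplacian, unique continuation, nodal set, Liouville reduction}
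\subjclass[2020]{Primary 35B60; secondary 35R11, 35J92}

\begin{document}

\begin{abstract}
We prove that for $p>2$ a nontrivial weak solution of the fractional $p$-Laplace equation with a bounded potential can vanish neither to infinite order at a point nor on a set of positive measure. In particular, the nodal set of every Dirichlet eigenfunction is a null set. The result holds in all dimensions and for all $s\in(0,1)$, it allows a bounded measurable conductivity, and it remains true when the classical $p$-Laplacian is added to the operator. We regard the equation as a fractional conductivity equation with a non-separable coefficient, and split it in a way that resembles the Liouville reduction used in the anisotropic inverse problem.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\geq1$, $s\in(0,1)$ and $p\in(1,\infty)$. The subject of this paper is the fractional $p$-conductivity operator
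$$ \Cp u(x):=PV\int_{\R^n}\gamma(x)\gamma(y)\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+sp}}\,dy, $$
where $\gamma$ is measurable and lies between two positive constants. Up to normalization, it is the fractional $p$-Laplacian $(-\Delta_p)^s$ when $\gamma\equiv1$, and the fractional conductivity operator of \cite{C20} when $p=2$. Its weak formulation is given in Section \ref{sec-eq}.

Consider a solution $u:\R^n\to\R$ of
\begin{equation}\label{model}
\Cp u=V|u|^{p-2}u\quad\mbox{ in }\Omega,
\end{equation}
where $\Omega\subset\R^n$ is open and $V\in L^\infty(\Omega)$. If $u$ vanishes in an open subset of $\Omega$, then in that subset \eqref{model} is a linear condition on $\gamma|u|^{p-2}u$, and a theorem of M. Riesz \cite{R38} gives $u\equiv0$. This argument does not apply to zero sets without interior, which leads to two questions:

\medskip
\textbf{Q1:} \emph{If $u$ vanishes to infinite order at a point of $\Omega$, must $u\equiv0$?}

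\medskip
\textbf{Q2:} \emph{If $u$ vanishes on a subset of $\Omega$ of positive measure, must $u\equiv0$?}
\medskip

For $p=2$ and $\gamma\equiv1$ both questions have positive answers, under suitable conditions on $V$ and $s$, by the works \cite{FF14,R15,GRSU20}. The proofs use frequency functions or Carleman estimates for the extension problem of \cite{CS07}. Unique continuation is also the basis of the fractional Calder\'on problem \cite{GSU20}, and it is the property in \textbf{Q2} that permits the recovery of a bounded potential from a single measurement \cite{GRSU20}.

These methods do not carry over to $p\neq2$, and unique continuation for the fractional $p$-Laplacian was recorded as an open problem in \cite{KLZ22}. The closest work known to us is the recent preprint of Grube \cite{G26}, which proves a unique continuation principle of strong type for $(-\Delta_p)^s$. We claim no priority for the cases of \textbf{Q1} which it covers. To our knowledge, \textbf{Q2} has not been answered for any $p\neq2$, even for eigenfunctions, and no earlier result on \textbf{Q1} allows a measurable conductivity.

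The classical counterparts of our questions concern the operator $\Delta_p$. They are well understood in the plane \cite{M88} and are notoriously difficult for $n\geq3$. For equations of $p$-Laplace type with rough coefficients, unique continuation may fail even from open sets \cite{Ma88}.

\medskip
Our formal reading of \eqref{model} comes from Covi's work \cite{C22} on the anisotropic fractional conductivity equation. There a coefficient $A(x,y)$ which is not a product of functions of $x$ and of $y$ is expanded in a series of such products. The fractional Liouville reduction of \cite{C20} can then be applied, and it produces an equation of Schr\"odinger type. Formally, \eqref{model} is a conductivity equation with the non-separable coefficient $\gamma(x)\gamma(y)|u(x)-u(y)|^{p-2}$. With $J(t):=|t|^{p-2}t$, in the region $|u(x)|<|u(y)|$ we have the separable expansion
\begin{equation}\label{binomial}
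J(u(x)-u(y))=-\sum_{k\geq0}\binom{p-1}{k}(-u(x))^k\,\frac{J(u(y))}{u(y)^k}.
\end{equation}
The term $k=0$ gives a linear operator with constant coefficients acting on the Liouville variable $v:=\gamma J(u)$. All the other terms contain the factor $u(x)$, so they add up to a potential. On a small ball $B$ the equation thus takes the form
\begin{equation}\label{formal}
(\mbox{interactions inside }B)+Q_B\,u=\gamma\,T_B,\qquad T_B(x):=\int_{\R^n\setminus B}\frac{v(y)}{|x-y|^{n+sp}}\,dy.
\end{equation}
The main new observation is that for $p>2$ the potential $Q_B$ is bounded below by a positive constant, unless $u\equiv0$. The first term of \eqref{formal} is homogeneous of degree $p-1>1$ in $u$. Near a zero of high order the potential therefore dominates the principal part, and $u$ is controlled by $T_B$.

One obstacle remains: $T_B$ depends on the values of $u$ far from $B$, which need not be small. Here we use the Taylor expansion of the kernel $|x-y|^{-n-sp}$. At a zero of infinite order the equation forces all the corresponding moments of $v$ to vanish, and then $T_B$ is as small as a superlinear power of $u$. Iterating this gain shows that $u=0$ in a ball.

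Several standard ideas enter the proof. The subtraction of a Taylor polynomial from a Riesz kernel is familiar from \cite{JK85}, the truncation by a barrier in De Giorgi's method is taken from \cite{CCV11}, and the passage from density points to zeros of infinite order is used for local equations in \cite{dFG92}.

\medskip
The following notion lets us treat both questions at once.

\begin{definition}
A measurable function $u$ is \emph{flat} at $x_0$ if for every $N\in\N$
$$\lim_{r\to0}r^{-n}\big|\{x\in B_r(x_0):|u(x)|>r^N\}\big|=0 .$$
\end{definition}

\begin{theorem}\label{main}
Let $n\geq1$, $s\in(0,1)$ and $p>2$, and let $\Omega\subset\R^n$ be open. Assume \ref{A1}--\ref{A3}. If $u$ is flat at some point of $\Omega$, then $u=0$ almost everywhere in $\R^n$. In particular, this conclusion holds in each of the following cases:
\begin{enumerate}[(i)]
\item there is $x_0\in\Omega$ such that $\int_{B_r(x_0)}|u|=O(r^N)$ as $r\to0$, for all $N\in\N$;
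\item $u=0$ on a subset of $\Omega$ of positive measure.
\end{enumerate}
\end{theorem}

Assumptions \ref{A1}--\ref{A3} are stated in Section \ref{sec-ass}. They say that $u$ is a weak solution of $\Cp u=f$ with $|f|\leq\Lambda|u|^q$ for some $q>1$. This includes \eqref{model}, for which $q=p-1$.

\begin{corollary}\label{cor}
Let $s\in(0,1)$ and $p>2$. The zero set in $\Omega$ of any Dirichlet eigenfunction of $(-\Delta_p)^s$ in a bounded open set $\Omega$ has measure zero, also in the presence of a bounded weight. If $(-\Delta_p)^su=0$ in $\Omega$ and $u$ is not constant in $\R^n$, then every level set of $u$ in $\Omega$ has measure zero.
\end{corollary}

The method also describes $u$ near its zeros of high order. Although $\gamma$ is only measurable, the leading term is a polynomial.

\begin{theorem}\label{leading}
Let $p>2$, assume \ref{A1}--\ref{A3}, and let $u\not\equiv0$. Suppose that $x_0\in\Omega$ and that $u(x)=O(|x-x_0|^\beta)$ for some $\beta>\frac{sp}{p-2}$. Then there is a nonzero homogeneous polynomial $P$ of degree $m\geq\beta$ such that
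$$u(x)=P(x-x_0)+o(|x-x_0|^m)\quad\mbox{ as }x\to x_0 .$$
\end{theorem}

Theorem \ref{main} also holds for $-\Delta_p+\eps(-\Delta_p)^s$, for every $\eps>0$ (see Theorem \ref{mixed}). The condition $p>2$ is essential to all our proofs, and we do not settle \textbf{Q1} or \textbf{Q2} for $1<p<2$.

\subsection{Organization of the article}
Section \ref{sec-prel} fixes the notation and treats the expansion of the kernel. Section \ref{sec-eq} contains the assumptions and the reduction lemma. In Section \ref{sec-est} we estimate the solutions of the reduced equation, and in Section \ref{sec-flat} we study flat points and the moments of $v$. The theorems stated above are proved in Section \ref{sec-proof}. Section \ref{sec-local} extends them to operators with a local part.

\section{Preliminaries}\label{sec-prel}

\subsection{Notation and fractional Sobolev spaces}
From now on $p>2$. We write
$$J(t):=|t|^{p-2}t,\qquad K(x):=|x|^{-n-sp},\qquad \dd w(x,y):=w(x)-w(y).$$
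We let $B_r:=B_r(0)$, and $\hB:=B_{\ell/2}(z)$ when $B=B_\ell(z)$. Suprema and infima are essential ones. The Gagliardo seminorm on an open set $O$ is given by
$$[w]^p_O:=\iint_{O\times O}|\dd w|^pK(x-y)\,dxdy,$$
and $W^{s,p}(O)$ consists of the $w\in L^p(O)$ with $[w]_O<\infty$. By the Sobolev and Poincar\'e inequalities \cite{DPV12}, there is a finite $p^*>p$ such that
\begin{equation}\label{sobolev}
\|w\|_{L^{p^*}(B_1)}\leq C[w]_{B_1}\quad\mbox{ for all }w\in W^{s,p}(B_1)\mbox{ supported in }B_{1/2}.
\end{equation}
We set $\theta:=1/p-1/p^*>0$. We shall need Stampacchia's lemma \cite[Chapter II, Lemma B.1]{KS80} in the following form.

\begin{lemma}\label{stamp}
Let $L:[k_0,\infty)\to[0,\infty)$ be nonincreasing and satisfy $(k'-k)L(k')^{1/p^*}\leq HL(k)^{1/p}$ for all $k'>k\geq k_0$. Then $L(k_0+CHL(k_0)^\theta)=0$, where $C=C(p,p^*)$.
\end{lemma}

\subsection{Separable expansion of the kernel}
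For $y\neq0$ and $m\geq0$ define
$$\Psi_\alpha(y):=\frac{(\partial^\alpha K)(-y)}{\alpha!},\qquad Z_m(x,y):=\sum_{|\alpha|=m}x^\alpha\Psi_\alpha(y).$$
Thus $Z_m(x,y)$ is the coefficient of $\rho^m$ in the Taylor series of $\rho\mapsto K(\rho x-y)$.

\begin{lemma}\label{kernel}
Let $R>0$, $\delta\in(0,1)$, $|x|\leq(1-\delta)R$ and $t\geq0$. Then for all $y\neq0$
$$\Big|\mathbf 1_{\{|y|>R\}}K(x-y)-\sum_{m<t}Z_m(x,y)\Big|\leq\delta^{-n-sp}R^t|y|^{-n-sp-t}.$$
\end{lemma}

\begin{proof}
Let $\xi:=|x|/|y|$, and let $\phi$ be the angle between $x$ and $y$. Then
$$|x-y|^2=|y|^2(1-\xi e^{i\phi})(1-\xi e^{-i\phi}).$$
The Taylor coefficients of $(1-\zeta)^{-(n+sp)/2}$ are positive, so the coefficients of $K(x-y)$ as a power series in $\xi$ are largest in modulus when $\phi=0$. Hence $K(x-y)=\sum_mZ_m(x,y)$ for $|x|<|y|$, and for all $y\neq0$
$$|Z_m(x,y)|\leq c_m\xi^mK(y)\leq c_m(1-\delta)^m(R/|y|)^mK(y),\qquad\mbox{where }\sum_mc_m\zeta^m=(1-\zeta)^{-n-sp}.$$
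If $|y|>R$ we sum this bound over $m\geq t$, and if $|y|\leq R$ we sum it over $m<t$. In both cases $(R/|y|)^m\leq(R/|y|)^t$, which gives the claim.
\end{proof}

\subsection{The theorem of Riesz}
The next lemma is the classical result of \cite{R38}. We include the proof because $sp$ may be an even integer.

\begin{lemma}\label{riesz}
Let $v$ vanish near $0$ and satisfy $\int|v|K<\infty$. If $\int v\Psi_\alpha=0$ for all $\alpha$, then $v=0$ almost everywhere.
\end{lemma}

\begin{proof}
The span $\mathcal D$ of the $\Psi_\alpha$ is the span of all derivatives of $K$. Since $\Delta|y|^{-b}=b(b+2-n)|y|^{-b-2}$, it contains $|y|^{-2k}K$ for all integers $k\geq0$. The identity
$$b\,y^{\alpha+e_i}|y|^{-b-2}=\alpha_i\,y^{\alpha-e_i}|y|^{-b}-\partial_i(y^\alpha|y|^{-b})$$
and induction on $|\alpha|$ show that $y^\alpha|y|^{-2k}K\in\mathcal D$ whenever $k\geq|\alpha|$. Take $k=|\alpha|$. The image of the measure $vK\,dy$ under $y\mapsto y/|y|^2$ is then finite, compactly supported and orthogonal to all polynomials. It vanishes by the Weierstrass theorem.
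\end{proof}

\section{The fractional $p$-conductivity equation}\label{sec-eq}

\subsection{Assumptions}\label{sec-ass}
For an open set $O$ let
$$\mathcal E_O(u,\varphi):=\frac12\iint_{O\times O}\gamma(x)\gamma(y)J(\dd u)\,\dd\varphi\,K(x-y)\,dxdy .$$
All functions are real valued, and we assume the following:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The function $\gamma$ is measurable, and $\nu\leq\gamma\leq\nu^{-1}$ in $\R^n$ for some $\nu>0$.
\item\label{A2} The function $u:\R^n\to\R$ belongs to $C(\Omega)\cap W^{s,p}_{loc}(\Omega)$, and $\int_{\R^n}|u|^{p-1}(1+|y|)^{-n-sp}dy<\infty$.
\item\label{A3} There are constants $q>1$, $\Lambda\geq0$ and a measurable function $f$ with $|f|\leq\Lambda|u|^q$ in $\Omega$ such that $\mathcal E_{\R^n}(u,\varphi)=\int f\varphi$ for all $\varphi\in W^{s,p}(\R^n)$ with compact support in $\Omega$.
\end{enumerate}
Continuity is not a restriction for \eqref{model}, whose weak solutions are locally bounded and H\"older continuous by the De Giorgi theory of \cite{DKP16,Co17}.

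Unless we say otherwise, the positive constants $c,C$ depend only on $n,s,p,\nu$.

\subsection{The reduction lemma}
Instead of the series \eqref{binomial} we use its first term and an exact remainder, which is valid for all $a,b\in\R$:
\begin{equation}\label{G}
J(a-b)=-J(b)+a\,G(a,b),\qquad G(a,b):=(p-1)\int_0^1|b-ta|^{p-2}dt .
\end{equation}
The function $G$ is continuous, positively homogeneous of degree $p-2$ and positive away from the origin. Therefore
\begin{equation}\label{Gbound}
c\,(|a|^{p-2}+|b|^{p-2})\leq G(a,b)\leq C(|a|^{p-2}+|b|^{p-2}).
\end{equation}
Let $v:=\gamma J(u)$. Write $f=Wu$, with $W:=0$ on $\{u=0\}$, so that $|W|\leq\Lambda|u|^{q-1}$. For a ball $B=B_\ell(z)$ with closure in $\Omega$ and for $x\in\hB$ define
\begin{align*}
T_B(x)&:=\int_{\R^n\setminus B}v(y)K(x-y)\,dy,\qquad \kappa_B:=\int_{\R^n\setminus B}|u(y)|^{p-2}K(z-y)\,dy,\\
Q_B(x)&:=\gamma(x)\int_{\R^n\setminus B}\gamma(y)G(u(x),u(y))K(x-y)\,dy-W(x).
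\end{align*}
These integrals converge by \ref{A2}.

\begin{lemma}[Liouville reduction]\label{reduction}
Assume \ref{A1}--\ref{A3}, $0\in\Omega$, $u(0)=0$ and $u\not\equiv0$. There are $r_0\in(0,1]$ and $\kappa_0>0$ such that $\overline{B_{r_0}}\subset\Omega$, $|u|\leq1$ in $B_{r_0}$, and the following holds for every ball $B=B_\ell(z)\subset B_{r_0}$. For all $\varphi\in W^{s,p}(\R^n)$ supported in $\hB$,
\begin{equation}\label{reduced}
\mathcal E_B(u,\varphi)+\int Q_B\,u\,\varphi=\int\gamma\,T_B\,\varphi .
\end{equation}
Moreover,
\begin{equation}\label{Qbound}
\kappa_B\geq\kappa_0\qquad\mbox{and}\qquad c\,\kappa_B\leq Q_B\leq C\big(\kappa_B+\ell^{-sp}\sup_B|u|^{p-2}\big)\quad\mbox{ in }\hB .
\end{equation}
\end{lemma}

\begin{proof}
By symmetry,
$$\mathcal E_{\R^n}(u,\varphi)=\mathcal E_B(u,\varphi)+\int_{\hB}\gamma(x)\varphi(x)\int_{\R^n\setminus B}\gamma(y)J(u(x)-u(y))K(x-y)\,dydx .$$
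Inserting \eqref{G} gives \eqref{reduced}. For $x\in\hB$ and $y\notin B$ the distances $|x-y|$ and $|z-y|$ are comparable. Thus \eqref{Gbound} gives, with $c_1=c_1(n,s,p,\nu)>0$,
$$2c_1\kappa_B\leq Q_B+W\leq C\big(\kappa_B+\ell^{-sp}\sup_B|u|^{p-2}\big)\quad\mbox{ in }\hB .$$
If $B\subset B_{r_0}$ and $|y|>r_0$, then $|z-y|\leq2|y|$. Hence
$$\kappa_B\geq\kappa_0:=\int_{|y|>r_0}|u(y)|^{p-2}K(2y)\,dy .$$
Since $u\not\equiv0$, this number is positive for small $r_0$, and it does not decrease as $r_0$ decreases. On the other hand $u$ and $W$ tend to $0$ at the origin. We can therefore choose $r_0$ so small that $|u|\leq1$ and $|W|\leq c_1\kappa_0$ in $B_{r_0}$, and \eqref{Qbound} follows.
\end{proof}

Replacing $u$ by $-u$ changes the sign of $T_B$ and leaves $Q_B$ and $\kappa_B$ unchanged. Each upper bound for $u$ below thus has a corresponding lower bound.

\section{Estimates for the reduced equation}\label{sec-est}

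In this section and the next we work under the hypotheses of Lemma \ref{reduction}. We set $\sigma:=sp$. With Section \ref{sec-local} in mind, after Lemma \ref{energy} we shall only use that $sp\leq\sigma\leq p$.

Fix a ball $B=B_\ell(z)\subset B_{r_0}$ and a number $M>0$ with $M\geq\sup_B|u|$. Define
$$E:=\ell^{-\sigma}M^{p-1},\qquad U(x):=\frac{u(z+\ell x)}{M},\qquad h(x):=\frac{(\gamma T_B-Q_Bu)(z+\ell x)}{E}.$$
Then $|U|\leq1$ in $B_1$ and $h\in L^\infty(B_{1/2})$. Equation \eqref{reduced} becomes
\begin{equation}\label{scaled}
\mathcal E_{B_1}(U,\varphi)=\int h\varphi\quad\mbox{ for all }\varphi\in W^{s,p}(\R^n)\mbox{ supported in }B_{1/2},
\end{equation}
where we still write $\gamma$ for the rescaled conductivity. Let $\psi(x):=24(|x|-1/4)_+$. For $k\geq-2$ define on $B_1$
$$w_k:=(U-k-\psi)_+,\qquad L(k):=|\{w_k>0\}| .$$
We have $0\leq w_k\leq3$, and $w_k$ vanishes outside $B_{3/8}$. Its extension by zero is admissible in \eqref{scaled}.

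\begin{lemma}\label{energy}
For all $k\geq-2$ and all $\varphi\in C_c^\infty(B_{1/8})$,
\begin{align}
c\,[w_k]_{B_1}^p&\leq CL(k)+\int hw_k,\label{E1}\\
\Big|\int h\varphi\Big|&\leq C\|\varphi\|_{C^1}\big(1+\|h\|_{L^1(B_{1/2})}\big)^{1-1/p}.\label{E2}
\end{align}
\end{lemma}

\begin{proof}
Let $g:=U-k-\psi$, so that $\dd U=\dd g+\dd\psi$. The number $J(\dd g+\dd\psi)-J(\dd\psi)$ has the sign of $\dd g$ and modulus at least $2^{2-p}|\dd g|^{p-1}$. Moreover $\dd w_k$ lies between $0$ and $\dd g$. By Young's inequality,
$$J(\dd U)\,\dd w_k\geq2^{2-p}|\dd w_k|^p-|\dd\psi|^{p-1}|\dd w_k|\geq c|\dd w_k|^p-C|\dd\psi|^p\big(\mathbf 1_{\{w_k>0\}}(x)+\mathbf 1_{\{w_k>0\}}(y)\big).$$
Since $\psi$ is Lipschitz, $\int_{B_1}|\dd\psi|^pK(x-y)dy\leq C$. Thus
\begin{equation}\label{lower}
\mathcal E_{B_1}(U,w_k)\geq c\,[w_k]^p_{B_1}-CL(k),
\end{equation}
and \eqref{E1} follows from \eqref{scaled}.

In $B_{1/4}$ we have $w_{-2}=U+2$, so \eqref{E1} gives $[U]^p_{B_{1/4}}\leq C(1+\|h\|_{L^1(B_{1/2})})$. If $\dd\varphi(x,y)\neq0$ and $x,y$ are not both in $B_{1/4}$, then $|x-y|\geq1/8$. H\"older's inequality now yields
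\begin{equation}\label{upper}
|\mathcal E_{B_1}(U,\varphi)|\leq C\big(1+[U]_{B_{1/4}}^{p-1}\big)\|\varphi\|_{C^1},
\end{equation}
which proves \eqref{E2}.
\end{proof}

\begin{lemma}\label{degiorgi}
Let $k_0\geq-2$ and $H\geq0$. If $h\leq H$ in $B_{1/2}\cap\{U>k_0\}$, then
$$\sup_{B_{1/4}}U\leq k_0+C(1+H)^{1/p}L(k_0)^\theta .$$
\end{lemma}

\begin{proof}
For $k'>k\geq k_0$ we have $\int hw_k\leq3HL(k)$ and $\{w_{k'}>0\}=\{w_k>k'-k\}$. By \eqref{sobolev} and \eqref{E1},
$$(k'-k)L(k')^{1/p^*}\leq\|w_k\|_{L^{p^*}}\leq C(1+H)^{1/p}L(k)^{1/p}.$$
We conclude by Lemma \ref{stamp}, as $\psi=0$ in $B_{1/4}$.
\end{proof}

The next proposition says that $u$ is controlled by $\gamma T_B/Q_B$, up to an error which is superlinear in $M$. Set
$$\tau:=\frac{\theta}{1+2\theta}\in(0,1),\qquad\vartheta:=1+\tau(p-2)\in(1,p-1).$$

\begin{proposition}\label{sup}
Let $\mu\geq-2M$ and assume that $\gamma T_B\leq\mu Q_B$ in $\hB$. Then
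$$u(z)\leq\mu+C\kappa_0^{-\tau}\ell^{-\sigma\tau}M^\vartheta .$$
\end{proposition}

\begin{proof}
Let $k:=\mu/M$. By \eqref{Qbound}, in $B_{1/2}\cap\{U>k\}$ we have
$$h\leq-\lambda(U-k),\qquad\mbox{where }\lambda:=c\,\kappa_0M/E=c\,\kappa_0\,\ell^\sigma M^{2-p}.$$
Hence \eqref{E1} gives $\lambda\int w_k^2\leq-\int hw_k\leq C$, and so $L(k+t)\leq C/(\lambda t^2)$ for all $t>0$. Lemma \ref{degiorgi} with $k_0=k+t$ and $H=0$ gives
$$U(0)\leq k+t+C(\lambda t^2)^{-\theta}.$$
The choice $t=\lambda^{-\tau}$ yields $U(0)\leq k+C\lambda^{-\tau}$. It remains to multiply by $M$.
\end{proof}

Conversely, the equation controls the polynomial part of $T_B$.

\begin{proposition}\label{poly}
For every polynomial $P$ of degree at most $d$,
$$\sup_{\hB}|P|\leq C_d\Big(\sup_{\hB}|T_B-P|+E+\kappa_B\fint_B|u|\Big),$$
where $C_d$ depends only on $d,n,s,p,\nu$.
\end{proposition}

\begin{proof}
Let $\widetilde P(x):=P(z+\ell x)/E$ and $X:=\sup_{B_{1/2}}|\widetilde P|$. We may assume that $X>0$. Let $Y\geq1$ be the expression in brackets divided by $E$. By \eqref{Qbound} we have $Q_B|u|\leq C(\kappa_B|u|+E)$, and thus
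$$\|h-\gamma\widetilde P\|_{L^1(B_{1/2})}\leq CY .$$
Fix a nonzero $\eta\in C_c^\infty(B_{1/8})$ with $\eta\geq0$, and let $\varphi:=\eta\widetilde P/X$. All norms on the polynomials of degree at most $d$ are equivalent, so $\|\varphi\|_{C^1}\leq C_d$ and $\int\gamma\widetilde P\varphi\geq X/C_d$. Now \eqref{E2} gives $X\leq C_dY+C_d(X+Y)^{1-1/p}$. Since $Y\geq1$, Young's inequality implies $X\leq C_dY$.
\end{proof}

\section{Flat points and moments}\label{sec-flat}

Let $\omega(r):=\sup_{B_r}|u|$ for $0<r\leq r_0$. We first show that flatness, which is a condition in measure, implies uniform vanishing to infinite order.

\begin{proposition}\label{flat}
If $u$ is flat at $0$, then $\omega(r)=O(r^N)$ for every $N\in\N$.
\end{proposition}

\begin{proof}
Fix $N$ and an integer $d>N(p-1)$. In this proof the constants may depend on $N,u,r_0$, but not on the numbers $A$ and $r$. Suppose that $A\geq1$, $0<r\leq r_0$ and
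\begin{equation}\label{hyp}
\omega(\rho)\leq A\rho^N\quad\mbox{ for all }\rho\in[r,r_0].
\end{equation}
We use Section \ref{sec-est} with $B=B_r$ and $M=Ar^N$. Consider the polynomial
$$P(x):=\sum_{m<d}\int_{|y|>r}Z_m(x,y)v(y)\,dy .$$
By Lemma \ref{kernel} with $R=r$, $\delta=1/2$, $t=d$, and by \eqref{hyp} and \ref{A2},
$$\sup_{\hB}|T_B-P|\leq Cr^d\int_{|y|>r}\frac{|u(y)|^{p-1}}{|y|^{n+sp+d}}\,dy\leq C\big(r^{-sp}M^{p-1}+r^d\big)\leq CE .$$
In the last step we used $r^d\leq r^{N(p-1)}\leq M^{p-1}$. Next,
$$\fint_B|u|\leq\eps M,\qquad\mbox{where }\eps=\eps(r):=r+\frac{|\{x\in B_r:|u(x)|>r^{N+1}\}|}{|B_r|}.$$
By flatness $\eps(r)\to0$ as $r\to0$. Proposition \ref{poly} now gives
$$|\gamma T_B|\leq C_1(E+\eps\kappa_BM)\quad\mbox{ in }\hB .$$
As $Q_B\geq c\kappa_B$, there is $C_2$ such that $h\leq C_1$ in $B_{1/2}\cap\{U>C_2\eps\}$. Let $k_0:=C_2\eps+\eps^{1/2}$. Chebyshev's inequality gives $L(k_0)\leq C\eps^{1/2}$. Applying Lemma \ref{degiorgi} to $u$ and to $-u$, we obtain
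$$\omega(r/4)\leq\big(C_2\eps+\eps^{1/2}+C\eps^{\theta/2}\big)Ar^N .$$
Hence there is $r_1\in(0,r_0]$, independent of $A$, such that for $r\leq r_1$ condition \eqref{hyp} implies $\omega(r/4)\leq A(r/16)^N$. This in turn gives $\omega(\rho)\leq A\rho^N$ for $\rho\in[r/16,r/4]$.

Choose $A\geq1$ such that $\omega(\rho)\leq A\rho^N$ on $[r_1/4,r_0]$. Applying the above with $r=4^{-j}r_1$ for $j=0,1,2,\dots$ extends this bound to all of $(0,r_0]$.
\end{proof}

For $t\geq0$ let
$$I_t:=\int_{\R^n}|u(y)|^{p-1}|y|^{-n-sp-t}\,dy .$$
If $I_t<\infty$, then for $m<t$ we can define the polynomials
$$P_m(x):=\int_{\R^n}Z_m(x,y)v(y)\,dy=\sum_{|\alpha|=m}x^\alpha\int_{\R^n}v\Psi_\alpha,\qquad S_t:=\sum_{m<t}P_m .$$
Their coefficients are the moments of $v$ mentioned in the Introduction.

\begin{lemma}\label{source}
Assume that $I_t<\infty$. The following estimates hold with $C$ independent of $t$.
\begin{enumerate}[(i)]
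\item If $B=B_r$ with $r\leq r_0$, then $\sup_{\hB}|T_B-S_t|\leq CI_tr^t$.
\item If $N\geq2$, $0<|z|\leq r_0/2$ and $B=B_{|z|/N}(z)$, then
$$\sup_{\hB}|T_B-S_t|\leq CN^{n+sp}I_t\,(1+1/N)^t|z|^t .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Lemma \ref{kernel} with $R=r$ and $\delta=1/2$, integrated against $|v|$.

For (ii) let $R:=(1+1/N)|z|$, so that $B\subset B_R$. If $x\in\hB$, then $|x|\leq(1-\delta)R$ with $\delta=1/(2N+2)$. By Lemma \ref{kernel},
$$\Big|\int_{|y|>R}v(y)K(x-y)\,dy-S_t(x)\Big|\leq CN^{n+sp}I_tR^t .$$
For the remaining points $y\in B_R\setminus B$ we have $|x-y|\geq R/(4N)$, and hence
$$K(x-y)\leq(4N)^{n+sp}R^t|y|^{-n-sp-t}.$$
Their contribution to $T_B(x)$ thus obeys the same bound.
\end{proof}

\begin{proposition}\label{moments}
If $u$ is flat at $0$, then $I_t<\infty$ and $S_t=0$ for all $t\geq0$.
\end{proposition}

\begin{proof}
Proposition \ref{flat} and \ref{A2} show that $I_t<\infty$ and that $\kappa_{B_r}\leq\int|u|^{p-2}K<\infty$. For small $r$ we may take $B=B_r$ and $M=r^{t+p}$, and then $E\leq r^t$. Proposition \ref{poly} and Lemma \ref{source}(i) give $\sup_{B_{r/2}}|S_t|=O(r^t)$ as $r\to0$. Since $S_t$ has degree less than $t$, it vanishes.
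\end{proof}

\section{Proof of the main theorems}\label{sec-proof}

In this section the constants may also depend on $u,r_0$ and $\kappa_0$.

\begin{proof}[Proof of Theorem \ref{main}]
In case (i) the function $u$ is flat at $x_0$ by Chebyshev's inequality. In case (ii) it is flat at every density point of its zero set. It is thus enough to prove the first statement. We may assume that $u$ is flat at $0\in\Omega$, which by continuity gives $u(0)=0$. Suppose by contradiction that $u\not\equiv0$, so that Sections \ref{sec-est} and \ref{sec-flat} apply.

For $t\geq1$ let $D(t)$ be the smallest number $D\geq2/r_0$ such that
$$|u(x)|\leq(D|x|)^t\quad\mbox{ for all }x\in B_{r_0}.$$
It is finite by Proposition \ref{flat}. We shall show that $D(t)$ stays bounded along a sequence $t\to\infty$.

Let $t$ be so large that $N:=\lfloor\vartheta t-p-1\rfloor\geq2$, and write $D:=D(t)$. Then
$$N+p+1\leq\vartheta t<N+p+2 .$$
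The constants below are independent of $t$. In $B_{r_0}$ we have $|u|\leq1$, and so $|u(y)|^{p-1}\leq|u(y)|^\vartheta\leq(D|y|)^{\vartheta t}$. Since $\vartheta t-N-sp\geq1$ and $r_0^{-N}\leq D^{\vartheta t}$,
\begin{equation}\label{IN}
I_N\leq D^{\vartheta t}\int_{B_{r_0}}|y|^{\vartheta t-N-n-sp}dy+Cr_0^{-N}\leq CD^{\vartheta t}.
\end{equation}

Let $0<|z|\leq r_0/2$, and take
$$\ell:=|z|/N,\qquad B:=B_\ell(z),\qquad M:=\big(D(1+1/N)|z|\big)^t\geq\sup_B|u| .$$
We have $S_N=0$ by Proposition \ref{moments}. Therefore Lemma \ref{source}(ii), \eqref{IN} and \eqref{Qbound} give
$$\frac{|\gamma T_B|}{Q_B}\leq CN^{n+sp}D^{\vartheta t}|z|^N\quad\mbox{ in }\hB .$$
Since $\sigma\tau\leq p$ and $(1+1/N)^{\vartheta t}\leq C$, we also have
$$\ell^{-\sigma\tau}M^\vartheta\leq CN^pD^{\vartheta t}|z|^{\vartheta t-p}\leq CN^pD^{\vartheta t}|z|^N .$$
Proposition \ref{sup}, applied to $u$ and to $-u$, now yields
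$$|u(z)|\leq CN^{n+p}D^{N+p+2}|z|^N .$$
We may take $C\geq1$. The same bound then holds for $r_0/2<|z|<r_0$, where $|u(z)|\leq1\leq(D|z|)^N$. Consequently
\begin{equation}\label{recursion}
\log D(N)\leq\Big(1+\frac{p+2}{N}\Big)\log D(t)+\frac{C\log N}{N}.
\end{equation}

Define $N_{j+1}:=\lfloor\vartheta N_j-p-1\rfloor$. As $\vartheta>1$, a sufficiently large choice of $N_0$ ensures that $N_{j+1}\geq\frac{1+\vartheta}{2}N_j$ for all $j$. Then
$$\prod_j\Big(1+\frac{p+2}{N_j}\Big)<\infty,\qquad\sum_j\frac{\log N_j}{N_j}<\infty,$$
and \eqref{recursion} shows that $D_*:=\sup_jD(N_j)$ is finite. For $|x|<1/D_*$ we get $|u(x)|\leq(D_*|x|)^{N_j}\to0$. Thus $u$ and $v$ vanish near $0$.

By Proposition \ref{moments} we have $\int v\Psi_\alpha=0$ for all $\alpha$. Lemma \ref{riesz} gives $v=0$ almost everywhere in $\R^n$, which contradicts $u\not\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
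An eigenfunction solves \eqref{model} with $\gamma\equiv1$ and bounded $V$. In the second statement, $u-a$ solves \eqref{model} with $V=0$ for every $a\in\R$. In both cases Theorem \ref{main}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{leading}]
Let $x_0=0$, and let $\beta_*$ be the supremum of the numbers $b$ such that $\omega(r)=O(r^b)$. By hypothesis $\beta_*>\sigma/(p-2)$, and by Theorem \ref{main} it is finite. We can therefore choose $b\in(\sigma/(p-2),\beta_*)$ such that
$$t:=b+\tau\big((p-2)b-\sigma\big)=\vartheta b-\sigma\tau>\beta_* .$$
Since $t<(p-1)b-sp$, we have $I_t<\infty$. Since $(p-2)b>sp$, the number
$$q_0:=(p-1)\int_{\R^n}\gamma|u|^{p-2}K$$
is finite, and it is positive because $u\not\equiv0$. Proposition \ref{poly} with $B=B_r$ and $M=Cr^b$, together with Lemma \ref{source}(i), gives $S_t(x)=O(|x|^b)$ as $x\to0$.

Fix $N\geq2$, let $B=B_{|z|/N}(z)$, and let $z\to0$. We claim that $Q_B/\gamma\to q_0$ uniformly in $\hB$. Indeed $W\to0$, and the region $|y|\leq4|z|$ contributes $O(|z|^{(p-2)b-sp})$ to the integral defining $Q_B$. In the region $|y|>4|z|$ the integrand is bounded by the integrable function
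$$C\big(\min\{|y|,1\}^{(p-2)b}+|u(y)|^{p-2}\big)K(y).$$
The claim follows by dominated convergence, as $G(0,u(y))=(p-1)|u(y)|^{p-2}$.

By Lemma \ref{source}(ii) we have $T_B=S_t+O(|z|^t)$ in $\hB$. We may thus take $M=C_N|z|^b$ larger than both $\sup_B|u|$ and $\sup_{\hB}|\gamma T_B/Q_B|$. Then $\ell^{-\sigma\tau}M^\vartheta=O(|z|^t)$, and Proposition \ref{sup} for $\pm u$ gives
$$\inf_{\hB}\frac{\gamma T_B}{Q_B}-C_N|z|^t\leq u(z)\leq\sup_{\hB}\frac{\gamma T_B}{Q_B}+C_N|z|^t .$$
If $S_t=0$, this implies $u(z)=O(|z|^t)$, which contradicts $t>\beta_*$. Hence $S_t$ has a nonzero homogeneous component $P_m$ of lowest degree, and $m<t$. For $x\in\hB$ we have $|P_m(x)-P_m(z)|\leq C|z|^m/N$, with $C$ independent of $N$. Therefore
$$\limsup_{z\to0}|z|^{-m}\big|u(z)-P_m(z)/q_0\big|\leq C/N .$$
Letting $N\to\infty$ proves the expansion with $P=P_m/q_0$. The hypothesis on $u$ then forces $m\geq\beta$.
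\end{proof}

\section{The effect of a local term}\label{sec-local}

The interactions inside $B$ were treated as an error term, and so a classical operator with the same homogeneity can be added to them.

\begin{theorem}\label{mixed}
Let $s\in(0,1)$ and $p>2$, and assume \ref{A1}, \ref{A2} and $u\in W^{1,p}_{loc}(\Omega)$. Let $F:\Omega\to\R^n$ be measurable, with
$$F\cdot\nabla u\geq\nu|\nabla u|^p,\qquad|F|\leq\nu^{-1}|\nabla u|^{p-1}.$$
Suppose that $|f|\leq\Lambda|u|^q$ for some $q>1$, and that
$$\int F\cdot\nabla\varphi+\mathcal E_{\R^n}(u,\varphi)=\int f\varphi$$
for all $\varphi\in W^{1,p}(\R^n)$ with compact support in $\Omega$. Then the conclusions of Theorem \ref{main} hold. Those of Theorem \ref{leading} hold for $\beta>p/(p-2)$.
\end{theorem}

\begin{proof}
Lemma \ref{reduction} holds with the same proof, for test functions in $W^{1,p}$ and with $\int F\cdot\nabla\varphi$ added to the left-hand side of \eqref{reduced}. In Section \ref{sec-est} we now set $\sigma:=p$. Equation \eqref{scaled} becomes
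$$\int\widetilde F\cdot\nabla\varphi+\ell^{p-sp}\mathcal E_{B_1}(U,\varphi)=\int h\varphi,\qquad\widetilde F(x):=(\ell/M)^{p-1}F(z+\ell x).$$
Here $\ell^{p-sp}\leq1$, and the pair $\widetilde F,U$ satisfies the same inequalities as $F,u$. On $\{w_k>0\}$ we have $\nabla w_k=\nabla U-\nabla\psi$, so Young's inequality gives
$$\int\widetilde F\cdot\nabla w_k\geq c\int|\nabla w_k|^p-CL(k).$$
Combining this with \eqref{lower}, we obtain
$$c\int|\nabla w_k|^p\leq CL(k)+\int hw_k .$$
This implies \eqref{E1}, because $[w]_O\leq C\|\nabla w\|_{L^p(O)}$ for every ball $O\subset B_1$. For $k=-2$ it also bounds $\|\nabla U\|^p_{L^p(B_{1/4})}$, and hence $[U]^p_{B_{1/4}}$, by $C(1+\|h\|_{L^1(B_{1/2})})$. Now \eqref{E2} follows from \eqref{upper} and H\"older's inequality for the local term.

Thus Lemma \ref{energy} holds with $\sigma=p$. The rest of Sections \ref{sec-est}--\ref{sec-proof} uses the equation only through that lemma and \eqref{Qbound}, and it requires only $sp\leq\sigma\leq p$.
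\end{proof}

\begin{remark}
Taking $F=|\nabla u|^{p-2}\nabla u$ and $\gamma$ constant, we get both unique continuation properties for $-\Delta_p+\eps(-\Delta_p)^s$, for all $\eps>0$ and in all dimensions. The theorem also allows measurable coefficients in the local part, for which the purely local statement can be false \cite{Ma88}. The lower bound on $Q_B$ comes from the nonlocal term and disappears as $\eps\to0$. Our argument therefore gives no information about $\Delta_p$ alone.
\end{remark}

\begin{thebibliography}{GRSU20}

\bibitem[CCV11]{CCV11} L. Caffarelli, C. H. Chan, A. Vasseur, \emph{Regularity theory for parabolic nonlinear integral operators}, J. Amer. Math. Soc. 24 (2011), 849--869.

\bibitem[CS07]{CS07} L. Caffarelli, L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007), 1245--1260.

\bibitem[Cov20]{C20} G. Covi, \emph{Inverse problems for a fractional conductivity equation}, Nonlinear Anal. 193 (2020), 111418.

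\bibitem[Cov22]{C22} G. Covi, \emph{Uniqueness for the anisotropic fractional conductivity equation}, arXiv preprint, December 2022.

\bibitem[Coz17]{Co17} M. Cozzi, \emph{Regularity results and Harnack inequalities for minimizers and solutions of nonlocal problems: a unified approach via fractional De Giorgi classes}, J. Funct. Anal. 272 (2017), 4762--4837.

\bibitem[dFG92]{dFG92} D. G. de Figueiredo, J.-P. Gossez, \emph{Strict monotonicity of eigenvalues and unique continuation}, Comm. Partial Differential Equations 17 (1992), 339--346.

\bibitem[DKP16]{DKP16} A. Di Castro, T. Kuusi, G. Palatucci, \emph{Local behavior of fractional $p$-minimizers}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1279--1299.

\bibitem[DPV12]{DPV12} E. Di Nezza, G. Palatucci, E. Valdinoci, \emph{Hitchhiker's guide to the fractional Sobolev spaces}, Bull. Sci. Math. 136 (2012), 521--573.

\bibitem[FF14]{FF14} M. M. Fall, V. Felli, \emph{Unique continuation property and local asymptotics of solutions to fractional elliptic equations}, Comm. Partial Differential Equations 39 (2014), 354--397.

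\bibitem[GRSU20]{GRSU20} T. Ghosh, A. R\"uland, M. Salo, G. Uhlmann, \emph{Uniqueness and reconstruction for the fractional Calder\'on problem with a single measurement}, J. Funct. Anal. 279 (2020), 108505.

\bibitem[GSU20]{GSU20} T. Ghosh, M. Salo, G. Uhlmann, \emph{The Calder\'on problem for the fractional Schr\"odinger equation}, Anal. PDE 13 (2020), 455--475.

\bibitem[Gru26]{G26} F. Grube, \emph{A strong-type unique continuation principle for the fractional $p$-Laplacian}, arXiv:2604.18571 (2026).

\bibitem[JK85]{JK85} D. Jerison, C. E. Kenig, \emph{Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, Ann. of Math. 121 (1985), 463--494.

\bibitem[KLZ22]{KLZ22} M. Kar, Y.-H. Lin, P. Zimmermann, \emph{Determining coefficients for a fractional $p$-Laplace equation from exterior measurements}, arXiv:2212.03057 (2022).

\bibitem[KS80]{KS80} D. Kinderlehrer, G. Stampacchia, \emph{An introduction to variational inequalities and their applications}, Academic Press, New York, 1980.

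\bibitem[Man88]{M88} J. J. Manfredi, \emph{$p$-harmonic functions in the plane}, Proc. Amer. Math. Soc. 103 (1988), 473--479.

\bibitem[Mar88]{Ma88} O. Martio, \emph{Counterexamples for unique continuation}, Manuscripta Math. 60 (1988), 21--47.

\bibitem[Rie38]{R38} M. Riesz, \emph{Int\'egrales de Riemann--Liouville et potentiels}, Acta Sci. Math. (Szeged) 9 (1938), 1--42.

\bibitem[R\"ul15]{R15} A. R\"uland, \emph{Unique continuation for fractional Schr\"odinger equations with rough potentials}, Comm. Partial Differential Equations 40 (2015), 77--114.

\end{thebibliography}

\end{document}
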